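# The percolation transition in preferential attachment graphs: critical clusters, the scaling window and the birth of the giant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic sizes of the largest percolation clusters in preferential attachment graphs with finite-variance degrees, along every sequence $p_n\to p_c$. At criticality the sizes, multiplied by $\log n/\sqrt n$, converge in probability. The giant is born in a window of width $(\log n)^{-3}$, at distance of order $(\log n)^{-2}$ above $p_c$. In this window the clusters have order $\sqrt n$, and their limit law is that of an Aldous–Limic multiplicative coalescent with random parameters. Above the window we find the size of the giant up to a factor $1+o(1)$. The results also cover uniform attachment and growing graphs with independent edges, where they prove a conjecture of Jorritsma, Maillard and Mörters.

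## 1. Introduction

Desmarais, Holmgren and Wagner [DHW] study broadcasting and percolation on preferential attachment trees. There the root cluster has order $n^{(p+\alpha)/(1+\alpha)}$, and clusters never merge as the tree grows. If each vertex sends $m\ge2$ edges, clusters do merge, and a giant appears at a threshold $p_c$. We describe this transition in two models.

**PA$(m,\alpha)$**, with $m\ge2$ and $0\le\alpha<1/m$. Start with one vertex. As in [DHW], a vertex that has received $d$ edges has weight $1+\alpha d$. Each new vertex sends $m$ edges to older vertices, chosen independently with probability proportional to weight. The case $\alpha=0$ is uniform attachment. The case $\alpha=1/(m+\delta)$ is attachment proportional to degree plus $\delta>0$.

**IG$(\gamma)$**, with $0\le\gamma<1/2$. Vertices $i<j$ are joined by independent Poisson$(i^{-\gamma}j^{\gamma-1})$ numbers of edges.

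Give the edges independent uniform labels, and call an edge open if its label is at most $p$. Let $|\mathcal C_1|\ge|\mathcal C_2|\ge\cdots$ be the sizes of the open clusters on the first $n$ vertices. Let $\mathcal C_n(v)$ be the cluster of $v$.

For PA put
$$\omega^2=\frac{m(m-1)(1+\alpha)p^2-\big(\frac{1-\alpha m}2-mp\big)^2}{(1+\alpha m)^2},\qquad p_c=\frac{1-\alpha m}{2\big(m+\sqrt{m(m-1)(1+\alpha)}\big)},$$
$$c_*=\frac{\sqrt{m(m-1)}}{1+\alpha m}\big(\alpha+(1+\alpha-\alpha m)p_c\big).$$
For IG put
$$\omega^2=(1-2\gamma)(p-p_c),\qquad p_c=\frac{1-2\gamma}4,\qquad c_*=\frac1{4(1-\gamma)}.$$
In both cases $\omega^2=c_1(p-p_c)+O((p-p_c)^2)$ with $c_1>0$. Define
$$S(t)=\frac{\sin\omega t}{\omega},\qquad T=\begin{cases}\pi/\omega,&p>p_c,\\ \infty,&p\le p_c.\end{cases}$$
Thus $S(t)=t$ at $p_c$, and $S(t)=\sinh(|\omega|t)/|\omega|$ below $p_c$.

### Previous results

- **Threshold.** Hazra, van der Hofstad and Ray [HHR] identified $p_c$ for the variants of PA in which weights are updated after each edge. They note that their method does not give the order of the transition.
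- **Giant.** Physicists predicted that the density of the giant in uniformly grown graphs is asymptotic to $A\exp(-c/\sqrt{p-p_c})$ [CHKNS, DMS, KD]. Rigorous results determine its logarithm to leading order; see [BJR, BR, R] for uniform models and [EMO] for Bernoulli preferential attachment. The sharpest of these [R] leaves a factor polynomial in $p-p_c$.
- **Subcritical phase.** Banerjee, Bhamidi, van der Hofstad and Ray [BBHR] proved convergence of the rescaled cluster sizes for fixed $p<p_c$ in PA$(2,0)$. They announce an extension to general PA.
- **Critical phase.** For the Bernoulli version of IG, Jorritsma, Maillard and Mörters [JMM] proved that $|\mathcal C_1|$ has order $\sqrt n/S(\log n)$ when $p_n\to p_c$ and $\limsup\omega^2\log^2n<\pi^2$. They conjecture that $|\mathcal C_1|/(ne^{-\pi/(2\omega)})$ converges to a constant when $\liminf\omega^2\log^2n>\pi^2$. They anticipate a secondary window "of unknown width" in between, and expect similar behaviour for genuine preferential attachment.

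The infinite-variance case is different, and is studied in [MS].

### Main result

For a decreasing sequence $c\in\ell^3\setminus\ell^2$ and $t\in\mathbb R$, let $\mathbf X(t,c)$ be the ordered lengths of the excursions above past minima of
$$s\mapsto ts+\sum_i\big(c_i\mathbf 1\{E_i\le c_is\}-c_i^2s\big),$$
where the $E_i$ are independent standard exponentials. This is the state at time $t$ of an eternal multiplicative coalescent [AL].

**Theorem.** Fix one of the models. There are a constant $y_*>0$ and random variables $\tau\in\mathbb R$ and $\zeta_1\ge\zeta_2\ge\cdots>0$, determined by the infinite critical graph, with the following properties. Almost surely $\zeta\in\ell^3\setminus\ell^2$, and $\sqrt i\,\zeta_i\to1$ in probability. Let $p=p_n\to p_c$ be any sequence, and put $\lambda_n=\log n-T$.

**(A) Below the window.** If $\lambda_n\to-\infty$, then
$$\frac{c_*S(\log n)}{\sqrt n}\,(|\mathcal C_i|)_{i\ge1}\to\zeta\quad\text{in probability in }\ell^3.$$
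At $p=p_c$, for each fixed vertex $v$, the quantity $|\mathcal C_n(v)|\log n/\sqrt n$ converges in probability to a finite, strictly positive limit.

**(B) In the window.** If $\lambda_n\to\lambda\in\mathbb R$, then
$$\frac{c_*}{\sqrt n}\,(|\mathcal C_i|)_{i\ge1}\to\mathbf X(\lambda-\tau,\zeta)\quad\text{in distribution in }\ell^3,$$
with $(E_i)$ independent of $(\tau,\zeta)$.

**(C) Above the window.** If $\lambda_n\to+\infty$, then in probability
$$\frac{|\mathcal C_1|}{ne^{-\pi/(2\omega)}}\to\frac{y_*}{c_*},\qquad\frac{|\mathcal C_2|}{|\mathcal C_1|}\to0.$$

To my knowledge all three parts are new in every one of these models. The constant $y_*$ is defined by an ordinary differential equation in Lemma 2. We record three consequences.

1. The window in (B) is
$$p=p_c+\frac{\pi^2}{c_1}\Big(\frac1{\log^2n}+\frac{2\lambda+o(1)}{\log^3n}\Big).$$
2. By a diagonal argument, (C) also holds if first $n\to\infty$ and then $p\downarrow p_c$. So any limiting giant density satisfies the predicted formula
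$$\theta(p)\sim\frac{y_*}{c_*}\exp\Big(-\frac{\pi}{2\sqrt{c_1(p-p_c)}}\Big).$$
3. The conjecture of [JMM] holds. Their edge probabilities are $q_{ij}=pi^{-\gamma}j^{\gamma-1}$ instead of $1-e^{-q_{ij}}$. The likelihood ratio has second moment at most $\exp(C\sum q_{ij}^3)=O(1)$, so (C) transfers by Cauchy–Schwarz.

**Method.** We follow the empirical Laplace transform of the cluster weights along adapted random characteristics. The deterministic equation behind this appears, for uniform attachment, in [DMS, KD]. Random characteristics are borrowed from random matrix theory [HL, SW]. The key point is that the area between the transform and its chord is almost a supermartingale along a characteristic, and that this area controls the noise.

## 2. One step of the dynamics

In PA put $\gamma=0$, $b=1+\alpha m$ and $\varphi(s)=s^m$. In IG put $\alpha=0$, $b=1/(1-\gamma)$ and $\varphi(s)=e^{b(s-1)}$, and give vertex $i$ weight $((n+1)/i)^\gamma$ at time $n$.

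In both models all weights are at least 1. The total weight $N_n$ is deterministic, with $N_n=bn+O(\sqrt n)$ and $N_{n+1}-N_n\to b$. A step has two stages.

1. *Attachment.* Vertex $n+1$ arrives with weight 1. It makes $M$ independent picks among the older vertices, proportionally to weight. Each pick creates an edge, open with probability $p$, and adds $\alpha$ to the weight of its target. Here $M=m$ in PA, and $M$ is Poisson with mean $N_n/(n+1)$ in IG.
2. *Rescaling.* All weights are multiplied by $\ell_n=((n+2)/(n+1))^\gamma$.

With $\mu=\varphi'(1)$ and $\mu_2=\varphi''(1)$, set
$$\kappa=\frac{p\sqrt{\mu_2}}b,\qquad a=b\kappa^2,\qquad\rho=\frac{\mu(\alpha+p)+\alpha\mu_2p^2}b,$$
$$f=\frac{1+2\alpha\mu p+\alpha^2(\mu+\mu_2p^2)}b,\qquad\nu=\frac12-\gamma-\rho.$$
Substitution gives $\omega^2=af-\nu^2$ and $\nu(p_c)>0$. We always take $p$ in a small neighbourhood of $p_c$ on which $|\omega|\le1/24$ and $\nu>0$.

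Write $\mathbb E_n$ for conditional expectation at time $n$. Write $w$ for the total weight of a cluster, and $w_n(v)$ for that of $\mathcal C_n(v)$. Sums without an index run over clusters. Let $W,W_1,W_2,\ldots$ be the weights of the clusters hit by independent picks. Sections 5–7 prove the theorem for weights, and Section 8 converts weights to sizes.

Let $\phi(s)=e^{-s}-1+s$ and $\chi(s)=2\phi(s)-s\phi'(s)$. The function $\chi$ is convex, $0\le\chi'\le1$, and $\chi(s)\asymp s(1-e^{-s})^2\asymp\min(s,s^3)$. Define
$$\Phi_n(z)=\sum\phi(zw),\qquad G_n(z)=\frac{\Phi_n'(z)}{N_n}=\mathbb E_n(1-e^{-zW}),$$
$$J_n(z)=\sum\chi(zw)=2\Phi_n(z)-z\Phi_n'(z).$$
A *collision* means that two picks of one step hit the same cluster. Splitting at $w=1/z$ shows that two given picks collide with probability
$$\sum(w/N_n)^2\le\frac{2G_n(z)}{zN_n}+4G_n(z)^2.\tag{1}$$

Let $\Delta h$ be the change of $\sum h(w)$ during attachment. If there is no collision, it equals
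$$\tilde\Delta h=h\Big(1+\sum_{i\text{ open}}(W_i+\alpha)\Big)+\sum_{i\text{ closed}}h(W_i+\alpha)-\sum_{i\le M}h(W_i).$$
Let $\mathcal O$ be the set of clusters hit by open picks. If $h$ is increasing and $h(0)=0$, then
$$\Delta h=h\Big(\sum_{\mathcal O}w\Big)-\sum_{\mathcal O}h(w)+R,\qquad0\le R\le(1+M)\sup_{[0,\,1+M+\sum_iW_i]}h'.\tag{2}$$
The same holds for $\tilde\Delta h$, with $\mathcal O$ counted with multiplicity. We call the part other than $R$ the *main term*.

Independence of the picks gives
$$\mathbb E_n\tilde\Delta\phi(z\,\cdot)=\mathcal H(z,G_n(z)),\tag{3}$$
where, with $Q=1-p+pe^{-\alpha z}(1-g)$,
$$\mathcal H(z,g)=e^{-z}\varphi(Q)-1+z+\mu\big[(1-p)(e^{-\alpha z}(1-g)-1)+g+\alpha z\big].$$
Differentiating,
$$\begin{aligned}\mathcal H_g&=\mu-\mu(1-p)e^{-\alpha z}-pe^{-(1+\alpha)z}\varphi'(Q),\\ \mathcal H_z&=1-e^{-z}\varphi(Q)+\alpha\big[\mu-(1-g)(\mu-\mathcal H_g)\big],\\ \mathcal H&=\tfrac b2(fz^2+2\rho zg+ag^2)+O((z+g)^3).\end{aligned}\tag{4}$$
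In IG, (3) holds exactly with the Poisson mean $N_n/(n+1)$ in place of $b$. This changes $\mathcal H$ and its derivatives locally by $O(n^{-1/2})$, and preserves its second-order zero at the origin. The change is absorbed in all error terms below.

**Lemma 1.** Fix $K$, and let $n$ be large. Let $z,z^+$ be determined at time $n$, and put $g=G_n(z)$ and $J=J_n(z)$. Assume
$$\frac1{K\sqrt n}\le z\le1,\qquad g\le Kz,\qquad\Big|z^+-z+\frac{(\gamma+\rho)z+ag}n\Big|\le\frac{Kz^2}n.$$
Then, with constants depending only on $K$ and the model:

(a) $\mathbb E_n\Phi_{n+1}'(z^+)=\Phi_n'(z)+b(fz+(\gamma+\rho)g)+O\big(z^2+J/(n^2z^3)\big)$, and the conditional variance is $O(J^2/(n^2z^4))$.

(b) $\mathbb E_nJ_{n+1}(z^+)\le J+O(z^3)$.

(c) With $w=w_n(v)$, we have $\mathbb E_ne^{-z^+w_{n+1}(v)}\le\exp\big(-zw+O(wz^2/n+w^2/n^2)\big)$.

*Proof.* Put $\hat z=\ell_nz^+=z-(\rho z+ag)/n+O(z^2/n)$ and $D=\mathbb E_n(1-e^{-zW})^2$. Then $D\asymp J/(nz)$ and $z^2/4\le D\le g$.

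Concavity of $G_n$ and the inequality $s^2e^{-s}\le(1-e^{-s})^2$ give, on $[z/2,2z]$,
$$G_n=O(z),\qquad G_n'=O(1),\qquad|G_n''|=O(D/z^2)=O(1/z).$$
In particular $G_n(\hat z)=g+O(z/n)$ and $G_n'(\hat z)=G_n'(z)+O(1/n)$. By (1), two given picks collide with probability $O(z^2)$. All moments of $M$ are bounded.

(a) Let $\psi(w)=w(1-e^{-\hat zw})$, so that $\Phi_{n+1}'(z^+)=\ell_n(\Phi_n'(\hat z)+\Delta\psi)$. Taylor's formula and the derivative of (3) give
$$\begin{aligned}\Phi_n'(\hat z)&=\Phi_n'(z)-b(\rho z+ag)G_n'(z)+O(z^2),\\ \mathbb E_n\tilde\Delta\psi&=b(fz+\rho g)+b(\rho z+ag)G_n'(z)+O(z^2).\end{aligned}$$
The terms containing $G_n'$ cancel. The factor $\ell_n$ adds $\gamma bg+O(z^2)$.

For both $\Delta\psi$ and $\tilde\Delta\psi$, the main term in (2) lies in $[0,\sum_iW_ie^{-\hat zW_i}]$, and $R\le2(1+M)$. The two increments differ only on a collision. Distinguishing whether pick $i$ belongs to the colliding pair, we get
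$$\mathbb E_n|\Delta\psi-\tilde\Delta\psi|\le C\big(z^2+|G_n''(\hat z)|/n+z^2G_n'(\hat z)\big)=O\big(z^2+D/(nz^2)\big).$$
This proves the formula for the mean.

For the variance, put $u_i=1-e^{-\hat zW_i}$. We have $W_ie^{-\hat zW_i}\le u_i/\hat z$ and $\psi'(w)\le2(1-e^{-\hat zw})$. So (2) gives
$$0\le\Delta\psi\le\hat z^{-1}\sum_{i\ne j}u_iu_j+C(1+M)^2\Big(z+\sum_iu_i\Big).$$
The second moment is $O(D^2/z^2+z^2+D)=O(D^2/z^2)$.

(b) Take $h=\chi(\hat z\,\cdot)$. By convexity, counting $\mathcal O$ with multiplicity can only increase the main term. Also $h'\le\hat z$. Hence $\mathbb E_n\Delta h\le\mathbb E_n\tilde\Delta h+O(z^3)$. By (3) and (4),
$$\mathbb E_n\tilde\Delta h=2\mathcal H-\hat z(\mathcal H_z+\mathcal H_gG_n')=b(\rho z+ag)(g-zG_n'(z))+O(z^3).$$
Since $J_n'=N_n(G_n-zG_n')$, the difference $J_n(\hat z)-J_n(z)$ is the negative of this expression, up to $O(z^3)$.

(c) Let $Y\ge0$ be the weight gained by the cluster of $v$ during attachment. If pick $i$ hits this cluster and there is no collision, then
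$$Y=\alpha+\mathbf 1\{i\text{ open}\}\Big(1+\sum_{j\ne i,\ j\text{ open}}(W_j+\alpha)\Big).$$
Summing over $i$ and subtracting the contribution of collisions gives
$$\mathbb E_n(1-e^{-\hat zY})\ge\frac w{N_n}\big(\mathcal H_g(\hat z,G_n(\hat z))-O(w/n+z^2)\big)=w(z-\hat z)-O(wz^2/n+w^2/n^2).$$
Now use $z^+w_{n+1}(v)=\hat z(w+Y)$ and $1-s\le e^{-s}$. ∎

## 3. The fluid limit

**Lemma 2.** There is a deterministic function $g_*$ such that $G_n\to g_*$ in probability, locally uniformly on $(0,\infty)$, as $n\to\infty$ and $p\to p_c$.

Moreover, there are a constant $y_*>0$ and a positive function $z_*(r)$ with the following property. Put $v_*=ag_*(z_*)-\nu z_*$, with all constants evaluated at $p_c$. Then, as $r\to\infty$,
$$\frac{e^{r/2}z_*}{\kappa r}\to y_*,\qquad e^{r/2}(z_*+rv_*)\to0,\qquad be^r\Big(2\int_0^{z_*}g_*-z_*g_*(z_*)\Big)\to y_*^2.\tag{5}$$

*Proof.* Put $P=\gamma z+\mathcal H_g/b$ and $F=\gamma g+\mathcal H_z/b$, at $p_c$. On $g\in[0,1]$ we have $c\min(z,1)\le P\le C(1+z)$.

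*Limit equation.* Let $z$ range over a compact subset of $(0,\infty)$. There each derivative of $G_n$ is bounded uniformly in $n$. We have $N_n(1-G_n(z))=\sum h(w)$ with $h(w)=we^{-zw}$, so $|G_{n+1}(z)-G_n(z)|\le C(1+M)/n$.

Collisions in clusters of weight at most $\sqrt n$ have probability $O(n^{-1/2})$. Collisions in heavier clusters only affect terms $h(w)$ with $w>\sqrt n$. Thus $\mathbb E_n|\Delta h-\tilde\Delta h|=o(1)$, and (3) yields
$$n\,\mathbb E_n(G_{n+1}-G_n)=F(z,G_n)-G_n+P(z,G_n)G_n'+o(1).$$
It follows that the functions $(s,z)\mapsto G_{\lfloor ne^s\rfloor}(z)$ are tight, and that their martingale parts vanish. Every limit point is a $C^1$ solution $G:\mathbb R\times(0,\infty)\to[0,1]$ of $\partial_sG=F-G+P\,\partial_zG$.

*Uniqueness.* Follow $\dot z=-P(z,G)$ backwards from $(s,z_0)$. This curve exists for all earlier times and tends to $z=\infty$. Along it, $G$ gives a solution $g:[z_0,\infty)\to[0,1]$ of
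$$g'=(g-F)/P.\tag{6}$$
As $z\to\infty$ we have $F_g\to\gamma$ and $P_g=O(e^{-z})$. So the $g$-derivative of the right side of (6) is at least $c/z$ for large $z$. A nonzero difference of two solutions would grow at least like $z^c$, which is impossible.

Hence $G(s,z)=g_*(z)$, the unique $[0,1]$-valued solution of (6).

*Asymptotics.* Solve $\dot z=-P(z,g_*(z))$ from some $z(0)>a/\nu$. Put $g=g_*(z)$ and $v=ag-\nu z$. Then $\dot g=F-g$ and $v(0)<0$.

By (4), $\mathcal H_g$ and $\mathcal H_z$ are nonnegative combinations of functions $1-e^{-cz}(1-g)^j$, with $c\ge0$ and integer $j\ge0$. Each of these is at most $cz+jg$. So $P$ and $F$ lie below their linearisations at the origin. Since $\omega=0$, this says
$$\dot z\ge-z/2-v,\qquad\dot v\le-v/2,$$
with equality up to $O((z+g)^2)$. Therefore $v$ stays negative, $z$ stays positive, and $g\le\nu z/a$. The lower bound on $P$ shows that $z\to0$ exponentially fast.

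Put $V=e^{t/2}v$ and $U=e^{t/2}(z+tv)$. Then
$$|\dot U|+|\dot V|\le C(1+t)^2z\,(|U|+|V|).$$
By Gronwall's inequality, $U$ and $V$ converge. Since $V$ is negative and nonincreasing, $V_\infty<0$.

Set $t_0=U_\infty/V_\infty$, $z_*(r)=z(r+t_0)$ and $y_*=-e^{-t_0/2}V_\infty/\kappa$. This gives the first two limits in (5). Integrating (6) gives $b\int_0^zg_*=\gamma bzg_*+\mathcal H(z,g_*)$. By (4),
$$b\Big(2\int_0^zg_*-zg_*\Big)=v^2/\kappa^2+O(z^3),$$
which gives the third. ∎

## 4. Random characteristics

Define the *mass* of a cluster at time $n$ by $x=\kappa w/\sqrt n$. Let $x_n$ be the ordered vector of masses, and $x_n(v)$ the mass of $\mathcal C_n(v)$. Put
$$\sigma_n(z)=\frac{\kappa^2\Phi_n'(z)}{nz}-\nu=\sum x^2\,\frac{1-e^{-zw}}{zw}-\nu,\qquad\sigma_n=\|x_n\|_2^2-\nu.\tag{7}$$

Fix a real *scale* $k\ge1$. Write $r_n=\log(n/k)$, $S_n=S(r_n)$ and $S_n'=S'(r_n)$. Let $I=\{n:L\le r_n\le T-u\}$ and $n_0=\min I$. The *characteristic* started from $y_{n_0}>0$ is the adapted sequence
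$$z_n=\kappa y_nS_ne^{-r_n/2},\qquad B_n=-y_n\big(S_nS_n'+S_n^2\sigma_n(z_n)\big),\qquad y_{n+1}=y_n+\frac{B_n}{nS_n^2}.\tag{8}$$
Given $K$, stop it at the first $n\in I$ for which
$$y_n\notin[1/K,K],\qquad\text{or}\qquad|B_n|>K,\qquad\text{or}\qquad J_n(z_n)>Kk.$$
Call this time $\mathsf s$, and put $\mathsf s=\sup I$ if there is no such $n$.

**Lemma 3.** Fix $K\ge1$ and $u_0>0$. There is a constant $C$ such that the following holds for all $k\ge1$, $L\ge C$ and $u\ge u_0$. With $\Theta=1/L+1/u$,
$$\mathbb E_{n_0}\sup_{n\le\mathsf s}|B_n-B_{n_0}|\le C\big(e^{-L/4}+\sqrt{\Theta/k}\big),\qquad\sup_{n\le\mathsf s}|y_n-y_{n_0}|\le C\Theta\sup_{n<\mathsf s}|B_n|,$$
$$\mathbb P_{n_0}\Big(\sup_{n\le\mathsf s}J_n(z_n)>Kk\Big)\le\frac{J_{n_0}(z_{n_0})/k+Ce^{-L/4}}K.$$

*Proof.* For $0<r<T$ we have $\frac2\pi\min(r,T-r)\le S(r)\le re^{r/24}$ and $|S'/S|\le|\omega|+1/S$. Hence
$$\sum_{n\in I}\frac1{nS_n^2}\le C\Theta,\qquad\sum_{n\in I}\frac{S_n^3e^{-r_n/2}}n\le Ce^{-L/4}.\tag{9}$$
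The bound on $y_n$ follows at once.

Let $n<\mathsf s$. By (8), $\sigma_n(z_n)$ is bounded, and $c/\sqrt n\le z_n\le1$. Put $v_n=z_n\sigma_n(z_n)$. Expanding (8) gives
$$z_{n+1}-z_n=-\frac{z_n/2+v_n}n+O(z_n/n^2).$$
Since $v_n=aG_n(z_n)-\nu z_n+O(z_n^2)$, Lemma 1 applies with $z=z_n$ and $z^+=z_{n+1}$. Part (a) and $\omega^2=af-\nu^2$ give
$$\mathbb E_n(v_{n+1}-v_n)=\frac{\omega^2z_n-v_n/2}n+O\Big(\frac{z_n^2}n+\frac k{n^3z_n^3}\Big),\qquad\operatorname{Var}_nv_{n+1}=O\Big(\frac{k^2}{n^4z_n^4}\Big).$$
Now $B_n=-\kappa^{-1}e^{r_n/2}(S_n'z_n+S_nv_n)$. Because $S''=-\omega^2S$, the linear terms in its drift cancel. Substituting $z_n\asymp S_ne^{-r_n/2}$ and $n=ke^{r_n}$, we obtain
$$|\mathbb E_n(B_{n+1}-B_n)|\le\frac{CS_n^3e^{-r_n/2}}n+\frac C{knS_n^2},\qquad\operatorname{Var}_nB_{n+1}\le\frac C{knS_n^2}.$$
Doob's inequality and (9) give the bound on $B_n$.

Finally, $z_n^3\le CkS_n^3e^{-r_n/2}/n$. By Lemma 1(b), $J_n(z_n)$ plus a constant multiple of the tail sum of these bounds is a nonnegative supermartingale up to $\mathsf s$. The maximal inequality and (9) finish the proof. ∎

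**Proposition 4.** For every small $\varepsilon>0$ and every $u>0$ there is $K$ with the following property. For each sufficiently large $L$ there are $k_0$ and $\delta>0$ such that, if $k\ge k_0$ and $|p-p_c|\le\delta$, some characteristic of scale $k$ satisfies
$$|y_n-y_*|\le\varepsilon,\qquad|B_n|\le\varepsilon,\qquad J_n(z_n)\le Kk\qquad\text{for all }n\in I$$
with probability at least $1-\varepsilon$.

*Proof.* Start from $y_{n_0}=e^{L/2}z_*(L)/(\kappa(p_c)L)$. Let $k\to\infty$ and $p\to p_c$, and then $L\to\infty$. By Lemma 2, the triple $(y_{n_0},B_{n_0},J_{n_0}(z_{n_0})/k)$ tends in probability to $(y_*,0,y_*^2)$.

Choose $K$ with $(y_*^2+2)/K<\varepsilon/2$ and $y_*\pm\varepsilon\in(1/K,K)$. By Lemma 3, the three bounds hold up to and including time $\mathsf s$ with probability at least $1-\varepsilon$. On that event $\mathsf s=\sup I$. ∎

## 5. Above the window

Assume $\lambda_n\to\infty$, and put $\vartheta=(\kappa y_*/a)e^{-T/2}$. Then $\vartheta\to0$ and $\vartheta^2n\to\infty$.

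Fix $u>0$ and apply Proposition 4 with $k=e^{\lambda_n+u}$. Then $r_n=T-u$, so $S_n\to u$ and $S_n'\to-1$. By (8), $\sigma_n(z_n)$ is close to $1/u$, and $z_n/z(u)$ is close to 1, where $z(u)=aue^{u/2}\vartheta$. Since $G_n$ is increasing and concave with $G_n(0)=0$, letting $\varepsilon\to0$ gives
$$G_n(z(u))/\vartheta\to e^{u/2}(1+\nu u)\quad\text{in probability.}\tag{10}$$

*Upper bound.* Fix $\varepsilon>0$. A cluster of weight at least $\varepsilon\vartheta N_n$ has $z(u)w\to\infty$. Letting $u\downarrow0$ in (10), we see that such clusters have total weight at most $(1+o_{\mathbb P}(1))\vartheta N_n$.

*Lower bound.* Apply (10) at time $n'=\lfloor(1-\varepsilon)n\rfloor$, with $u$ small. Call a cluster at that time *large* if $w>1/z(u)$. The other clusters contribute at most $2\varepsilon G_{n'}(z(u))$ to $G_{n'}(z(\varepsilon u))$. So with high probability the large clusters have total weight between $(1-5\varepsilon)\vartheta N_{n'}$ and $4\vartheta N_{n'}$. Their number is then at most $Cu\vartheta^2n$.

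Split the large clusters into two classes, each of weight at least $\varepsilon\vartheta N_{n'}$. Weights never decrease. So each step from $n'$ to $n$ joins the classes with conditional probability at least $c\varepsilon^2\vartheta^2$. The probability that some such split is never joined is at most
$$2^{Cu\vartheta^2n}\exp(-c\varepsilon^3\vartheta^2n).$$
This tends to 0 if $u$ is small compared with $\varepsilon^3$. Hence one cluster at time $n$ has weight at least $(1-O(\varepsilon))\vartheta N_n$.

The two largest weights therefore satisfy
$$w_{(1)}=(1+o_{\mathbb P}(1))\,\frac{y_*}\kappa\,ne^{-T/2},\qquad w_{(2)}=o_{\mathbb P}(w_{(1)}).\tag{11}$$
Also, (1) and (10) give $\sum w^2=O_{\mathbb P}(n^2e^{-T})$.

## 6. Below the window

Write $t=\log n$, and define
$$\zeta^n=S(t)x_n,\qquad\tau_n=-S(t)S'(t)-S(t)^2\sigma_n,\qquad\Psi_n(y)=\tau_ny+\sum_i\zeta_i^n\phi(y\zeta_i^n).$$
By (7),
$$\Psi_n(y)=-y\big(S(t)S'(t)+S(t)^2\sigma_n(z)\big)\quad\text{for }z=\kappa yS(t)/\sqrt n.\tag{12}$$
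In particular, $B_n=\Psi_n(y_n)$ along a characteristic of scale 1. Let $I_L=\{n:L\le\log n\le T-L\}$.

**Step 1: a priori bounds.** Fix $\varepsilon$. Take the characteristic of Proposition 4, with $u=1$ and a fixed $k\ge k_0$. Let
$$q=\frac{S(t)}{S(r_n)}=S'(\log k)+S(\log k)\frac{S'(r_n)}{S(r_n)},\qquad\hat y_n=\frac{\sqrt k\,y_n}q.$$
Then $z_n=\kappa\hat y_nS(t)/\sqrt n$. Using (8), (12) and the identity $S(t)S'(r_n)-S'(t)S(r_n)=S(\log k)$, we get
$$\Psi_n(\hat y_n)/\hat y_n=qS(\log k)+q^2B_n/y_n.$$
As $L\to\infty$ and $p\to p_c$, we have $q\to1$ uniformly on $I_L$. So for large $L$ and $p$ near $p_c$, with probability at least $1-\varepsilon$, all $n\in I_L$ satisfy
$$\hat y_n=(y_*+O(\varepsilon))\sqrt k,\qquad\frac{\Psi_n(\hat y_n)}{\hat y_n}=\log k+O(\varepsilon),\qquad\sum_i\chi(\hat y_n\zeta_i^n)\le Kk.\tag{13}$$
Here $K$ depends on $\varepsilon$ but not on $k$. Since $\chi(s)\asymp\min(s,s^3)$ and $\phi(s)\le s^2/2$, it follows that
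$$|\tau_n|+\|\zeta^n\|_3\le C(\varepsilon,k),\qquad\sum_{i:\,\zeta_i^n\le k^{-1/2}}(\zeta_i^n)^3\le CKk^{-1/2}.\tag{14}$$

Note that $\zeta_i^n\le\|\zeta^n\|_3\,i^{-1/3}$, and that $k$ can be arbitrarily large. Hence $(\tau_n,\zeta^n)$ is tight in $\mathbb R\times\ell^3$ whenever $p\to p_c$ and $\lambda_n\to-\infty$. At $p=p_c$ the bounds hold simultaneously for all large $n$, so the sequence is almost surely relatively compact.

**Step 2: $\Psi_n$ stabilises.** Fix $y>0$, and start a characteristic of scale 1 from $y$ at $n_0=\min I_L$, taking $u=L$. By (14), $B_{n_0}$ and $J_{n_0}(z_{n_0})$ are bounded in probability.

Apply Lemma 3 with $K$ large and then $L$ large, noting that $\Theta=2/L$. With probability close to 1, the characteristic is not stopped early, and $y_n$ and $B_n$ change arbitrarily little on $I_L$. Also $|\Psi_n'(y)|\le|\tau_n|+y\|\zeta^n\|_3^3$, which is controlled by (14). Therefore
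$$\sup_{n\in I_L}|\Psi_n(y)-\Psi_{n_0}(y)|\to0\quad\text{in probability as }L\to\infty,\ p\to p_c.\tag{15}$$

**Step 3: convergence.** For decreasing $\zeta\in\ell^3$, the function $\Psi(y)=\tau y+\sum_i\zeta_i\phi(y\zeta_i)$ depends continuously on $(\tau,\zeta)$. It also determines $(\tau,\zeta)$, because $\Psi'(0)=\tau$ and $\Psi''$ is the Laplace transform of $\sum_i\zeta_i^3\delta_{\zeta_i}$.

At $p_c$, (15) shows that $\Psi_n(y)$ converges almost surely for each rational $y>0$. By relative compactness, $(\tau_n,\zeta^n)$ converges almost surely. Call the limit $(\tau,\zeta)$, and let $\Psi$ be its function.

Now let $p\to p_c$ and $\lambda_n\to-\infty$. For fixed $L$, the percolated graph at time $n_0$ agrees with the critical one with probability tending to 1. So (15) gives $\Psi_n(y)\to\Psi(y)$ in probability. With tightness, this yields
$$(\tau_n,\zeta^n)\to(\tau,\zeta)\quad\text{in probability in }\mathbb R\times\ell^3.\tag{16}$$

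**Step 4: the shape of $\zeta$.** Let $n\to\infty$ in (13) at $p_c$. Since $\Psi(y)/y$ is nondecreasing, using the two scales $k=(1\pm C\varepsilon)(R/y_*)^2$ gives
$$\Psi(R)/R-2\log(R/y_*)\to0\quad\text{in probability as }R\to\infty.\tag{17}$$
As $\Psi(R)/R\le\tau+\sum_i\zeta_i^2$, we have $\zeta\notin\ell^2$ almost surely. In particular every $\zeta_i$ is positive.

By (17), every sequence $R\to\infty$ has a subsequence along which, almost surely,
$$\Psi(cR)/R-2c\log(R/y_*)\to2c\log c\quad\text{for all rational }c>0.$$
These functions of $c$ are convex with concave derivatives. So their second derivatives converge: $R\sum_i\zeta_i^3e^{-cR\zeta_i}\to2/c$. By the continuity theorem for Laplace transforms, $R\sum_i\zeta_i^3\delta_{R\zeta_i}\to2\,dx$ vaguely. Hence
$$R^{-2}\#\{i:1<R\zeta_i\le A\}\to1-A^{-2}.$$
Moreover, $\sum_i\zeta_i(1-e^{-R\zeta_i})^2=\Psi(2R)-2\Psi(R)=O(R)$, so $\#\{i:R\zeta_i>A\}=O(R^2/A)$. Thus $\#\{i:\zeta_i>1/R\}\sim R^2$ in probability. Equivalently, $\sqrt i\,\zeta_i\to1$ in probability.

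**Step 5: a fixed vertex at $p_c$.** The sequence $x_n(v)\log n$ is bounded, and each term is at least $\sqrt{n/(n+1)}$ times the previous one. It eventually avoids any compact interval in $(0,\infty)$ that contains no $\zeta_i$. It can therefore cross such an interval downwards only finitely often, so it converges almost surely.

To see that the limit is positive, take the characteristic of Proposition 4. Before $\mathsf s$, Lemma 1(c) gives
$$\mathbb E_ne^{-z_{n+1}w_{n+1}(v)}\le e^{-z_nw_n(v)}+C\big(z_n/n+(nz_n)^{-2}\big).$$
By (9), the errors sum to $O(e^{-L/4}+1/k)$. If $\mathsf s=\infty$ and the limit is zero, then $z_nw_n(v)\to0$. So by Fatou's lemma the limit is zero with probability at most
$$\varepsilon+\mathbb Ee^{-z_{n_0}w_{n_0}(v)}+C(\varepsilon)(e^{-L/4}+1/k).$$
Vertex $v$ receives an open edge at step $n$ with conditional probability at least $c/n$, so $w_n(v)\to\infty$. Also $z_{n_0}\to z_*(L)>0$ as $k\to\infty$. Let $k\to\infty$, then $L\to\infty$, then $\varepsilon\to0$.

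## 7. Inside the window

For a finite vector $\xi$ of masses, join $i$ and $j$ independently with probability $1-e^{-q\xi_i\xi_j}$. Let $\mathrm{MC}(\xi,q)$ be the ordered masses of the components. We use the following result.

**Aldous–Limic** [AL, Proposition 7]. *Let $\xi^n$ be finite decreasing vectors. Suppose that $\|\xi^n\|_2\to0$, and that $\xi^n/\|\xi^n\|_2^2\to c$ in $\ell^3$ with $c\notin\ell^2$. Then $\mathrm{MC}(\xi^n,\|\xi^n\|_2^{-2}+t)\to\mathbf X(t,c)$ in distribution in $\ell^2$.*

We may replace $t$ by $t_n\to t$. To see this, apply the result at $t-1$. Then use the scaling $\mathrm{MC}(\xi,q)\overset d=q^{-1/2}\mathrm{MC}(q^{1/2}\xi,1)$ and the Feller property of the multiplicative coalescent on $\ell^2$ [A, Proposition 5].

Assume $\lambda_n\to\lambda$. Fix $L>|\lambda|$ and put $n_1=\lfloor e^{T-L}\rfloor$. In this section $j$ ranges over $[n_1,n]$.

**Step 1: three estimates.** Let $d_j(\eta)=\sum_{x\le\eta}x^2-\nu$, where the sum is over the masses at time $j$.

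- **(W1)** $\max_j\|x_j\|_2=O_{\mathbb P}(1)$.
- **(W2)** For fixed $\eta$, $\min_jd_j(\eta)\ge-o_{\mathbb P}(1)$. Also $\max_jd_j(\eta)\le o_{\mathbb P}(1)$ when first $n\to\infty$ and then $\eta\to0$.
- **(W3)** If $j_0$ is a stopping time and $v$ is chosen at time $j_0$, then $\min_{j\ge j_0}x_j(v)\ge x_{j_0}(v)-o_{\mathbb P}(1)$.

To prove these, apply Proposition 4 with $u=1$ and a large fixed $k$. Here $S_j=\log k+O(L)$. For large $n$, with probability at least $1-\varepsilon$, all $j$ satisfy
$$z_jw=h_jx,\quad\text{where }h_j=y_jS_j\sqrt k=(y_*+O(\varepsilon))\sqrt k\log k,$$
$$\Big|\sum x^2\,\frac{1-e^{-h_jx}}{h_jx}-\nu\Big|\le\frac2{\log k},\qquad\sum\chi(h_jx)\le Kk.\tag{18}$$
The second inequality in (18) bounds the largest mass, and the first then gives (W1).

The upper bound in (W2) follows by letting $\eta\to0$ and then $k\to\infty$. For the lower bound, masses above $\eta$ contribute at most $\|x_j\|_2^2/(h_j\eta)$ to the first sum. By (W1) this is negligible as $k\to\infty$.

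For (W3), stop at $\mathsf s$ or when $\|x_j\|_2$ exceeds a large constant. Until then, the errors in Lemma 1(c) sum to at most some $C(\varepsilon)$ when $n$ is large, and this constant does not depend on $k$. By the maximal inequality for nonnegative supermartingales, with probability $1-O(\varepsilon)$,
$$h_jx_j(v)\ge h_{j_0}x_{j_0}(v)-C'(\varepsilon)\quad\text{for all }j\ge j_0.$$
Divide by $h_j$, and let $k\to\infty$ and then $\varepsilon\to0$.

**Step 2: an embedded coalescent.** Fix $\eta\in(0,1/2)$. Let $\mathcal D_1,\ldots,\mathcal D_l$ be the clusters of mass above $\eta$ at time $n_1$, in decreasing order. By (W1), $l$ is bounded in probability. Let $\xi_i$ be $1-\eta$ times the mass of $\mathcal D_i$.

Apply (W3) at time $n_1$, and at each of the fewer than $l$ times at which some of these clusters merge. It follows that, with high probability, every cluster $\mathcal C$ at every time $j$ satisfies
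$$x(\mathcal C)\ge\sum_{\mathcal D_i\subseteq\mathcal C}\xi_i,\qquad\frac{w(\mathcal C)}{N_j}\ge\sum_{\mathcal D_i\subseteq\mathcal C}\frac{\xi_i}{\kappa b\sqrt j}.\tag{19}$$

Using extra randomness, give each pick at step $j$ at most one label. Label $i$ is given with conditional probability exactly $\xi_i/(\kappa b\sqrt j)$, independently over picks and independently of which edges are open. While (19) holds, we can arrange that a pick labelled $i$ hits the cluster containing $\mathcal D_i$. If (19) fails, assign the labels independently of the targets.

Link $i$ and $i'$ when one new vertex has open picks with both labels. Let $X_j$ be the ordered $\xi$-masses of the components of the link graph at time $j$.

A given link is created at step $j$ with conditional probability
$$\frac{\mu_2p^2\xi_i\xi_{i'}}{\kappa^2b^2j}+O(j^{-3/2})=\frac{\xi_i\xi_{i'}}j+O(j^{-3/2}).$$
Three labelled picks occur with probability $O(j^{-3/2})$, and the labels at different steps are independent. So, given the state at $n_1$, the law of $X_n$ is within $o_{\mathbb P}(1)$ of that of $\mathrm{MC}(\xi,L+\lambda)$ in total variation. Also
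$$j\,\mathbb E_j\big(\|X_{j+1}\|_2^2-\|X_j\|_2^2\big)=\|X_j\|_2^4-\|X_j\|_4^4+o(1).\tag{20}$$

**Step 3: the embedded coalescent accounts for all large clusters.** While $\sigma_j$ is bounded, we claim that
$$j\,\mathbb E_j(\sigma_{j+1}-\sigma_j)\le\sigma_j^2+\omega^2-\|x_j\|_4^4+O(j^{-1/2}).\tag{21}$$
Take $h(w)=w^2$ and $s=G_j'(0)$. Differentiating (3) twice at 0 gives $\mathbb E_j\tilde\Delta h=b(f+2\rho s+as^2)$, and $as=\sigma_j+\nu+O(j^{-1/2})$. After rescaling, this accounts for $\sigma_j^2+\omega^2$.

The main term of $\Delta h$ in (2) omits the products $W_iW_{i'}$ of colliding open picks. Their expected sum is $\mu_2p^2\sum w^4/N_j^2$, which accounts for $-\|x_j\|_4^4$. The remainders $R$ matter only on a collision, which has probability $O(1/j)$. Since all cluster weights are $O(\sqrt j)$, they contribute $O(j^{-1/2})$. This proves (21).

Put $\mathcal E_j=\sigma_j-\|X_j\|_2^2$. Stop when $\sigma_j>K'$, or (19) fails, or $d_j(\eta/2)<-\eta$. The last two events have probability $o(1)$. The first has small probability if $K'$ is large.

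Let $\bar x_j$ be the ordered vector of masses above $\eta/2$. Before stopping, each component of the link graph lies in one cluster. So by (19), the partial sums of $\bar x_j$ dominate those of $X_j$, and $\|x_j\|_4\ge\|X_j\|_4$. Abel summation gives $\langle\bar x_j,X_j\rangle\ge\|X_j\|_2^2$. Hence
$$\|\bar x_j-X_j\|_2^2\le\|\bar x_j\|_2^2-\|X_j\|_2^2\le\mathcal E_j+\eta.\tag{22}$$
Subtracting (20) from (21), we get for large $n$
$$\mathbb E_j(\mathcal E_{j+1}-\mathcal E_j)\le\frac{(\sigma_j+\|X_j\|_2^2)\mathcal E_j+o(1)}j\le\frac{C(K')}j(\mathcal E_j+2\eta).$$

By (W1) and (W2), $\mathcal E_{n_1}\to0$ in probability as $n\to\infty$ and then $\eta\to0$. Condition on the state at $n_1$, with $\sigma_{n_1}\le K'$. The stopped value of $\mathcal E+2\eta$ is bounded below by a constant depending on $K'$ and $\eta$, and is nonnegative outside an event of probability $o(1)$. Gronwall's and Markov's inequalities now give $\mathcal E_n\to0$ in the same iterated limit. By (22),
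$$\|x_n-X_n\|_\infty\to0\quad\text{in probability as }n\to\infty\text{ and then }\eta\to0.\tag{23}$$

**Step 4: the limit.** By a diagonal argument, choose $L=L_n\to\infty$ and $\eta=\eta_n\to0$ such that the total variation error of Step 2 and the error in (23) tend to 0, and
$$L\eta\to0,\qquad\omega L^2\to0,\qquad L^2\mathcal E_{n_1}\to0\text{ in probability}.$$
Apply (16) at time $n_1$. There $S(\log n_1)=L+o(1)$ and $S'(\log n_1)=-1+o(1/L)$. We obtain, in probability,
$$L\xi\to\zeta\text{ in }\ell^3,\qquad\|\xi\|_2^{-2}-L\to\tau.$$
Thus $L+\lambda=\|\xi\|_2^{-2}+\lambda-\tau+o_{\mathbb P}(1)$.

Pass to almost surely convergent subsequences, and apply the Aldous–Limic theorem conditionally on $\xi$. This gives $X_n\to\mathbf X(\lambda-\tau,\zeta)$ in distribution in $\ell^2$. The difference $x_n-X_n$ tends to 0 in $\ell^\infty$ and is bounded in $\ell^2$, both in probability. Hence
$$x_n\to\mathbf X(\lambda-\tau,\zeta)\quad\text{in distribution in }\ell^3.\tag{24}$$

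## 8. From weights to sizes

Put $\varrho=1+\alpha(1+1/p-m)$ in PA, and $\varrho=1+\gamma/p-\gamma/(1-\gamma)$ in IG. In both models $\kappa\varrho\to c_*$ as $p\to p_c$.

**Lemma 5.** Let $p\to p_c$, and put $\beta=\max(n^{-1/2},e^{-T/2})$. Then
$$\max_{\mathcal C}\big|w(\mathcal C)-\varrho|\mathcal C|\big|=O_{\mathbb P}(\beta^{9/8}n).$$

*Proof.* If $\alpha=\gamma=0$, weights equal sizes. Assume otherwise.

*Few cycles.* Let $\Sigma_j=\sum w^2$ at time $j$. This is nondecreasing in $j$. Along any sequence $j\to\infty$, $p\to p_c$,
$$\Sigma_j=O_{\mathbb P}(j+j^2e^{-T}).$$
Indeed, after passing to a subsequence, this follows from (16), (W1) or the last line of Section 5.

Let $\mathrm{sp}$ be the number of open edges in excess of a spanning forest. It increases only at a collision, and then by at most $M$. With $n'=\lceil\beta^{1/2}n\rceil$, its compensator is at most
$$C\sum_{j\le n}\min(1,\Sigma_j/j^2)\le C\big(\sqrt{\Sigma_{n'}}+\Sigma_n/n'\big)=O_{\mathbb P}(\beta^{5/4}n).$$
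Stopping when the compensator becomes large and using Markov's inequality gives $\mathrm{sp}=O_{\mathbb P}(\beta^{5/4}n)$.

*Few internal edges.* In PA, let $Y$ be the number of closed edges with both ends in one cluster. In IG, let $Y=\sum i^{-\gamma}j^{\gamma-1}$, summed over pairs $i<j$ in the same cluster.

Raise $p$ to $p+\beta^{1/8}$. The increment is smaller than any power of $1/\log(1/\beta)$, so $\beta$ changes by a bounded factor, and the bound on $\mathrm{sp}$ still holds. The number of newly opened edges inside old clusters is conditionally binomial or Poisson, with mean at least $\beta^{1/8}Y$. Each such edge increases $\mathrm{sp}$. Hence $Y=O_{\mathbb P}(\beta^{9/8}n)$.

*Counting edges.* The following fluctuation argument goes back to [AKN]. Let $e(\mathcal C)$ be the number of open edges in $\mathcal C$. In PA, let $e^*(\mathcal C)$ be the number of all edges touching $\mathcal C$. In IG, let it be the total intensity of the pairs touching $\mathcal C$.

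Explore the cluster of a vertex by testing these edges or pairs one at a time. In PA, given the underlying graph, this reads an i.i.d. Bernoulli$(p)$ sequence. In IG it reads consecutive intervals of a Poisson process of rate $p$. Chernoff bounds and a union bound give, with high probability,
$$|e(\mathcal C)-pe^*(\mathcal C)|\le\big(1+\sqrt{e^*(\mathcal C)}\big)\log^2n\quad\text{for all }\mathcal C.\tag{25}$$
We have $e(\mathcal C)=|\mathcal C|+O(\mathrm{sp}+1)$. Summing degrees in PA gives
$$e^*(\mathcal C)=(m-1)|\mathcal C|+\frac{w(\mathcal C)-|\mathcal C|}\alpha+O(Y+\mathrm{sp}+1).$$
In IG, the total intensity at vertex $i$ is $\frac1{1-\gamma}+\frac{((n+1)/i)^\gamma-1}\gamma+O(i^{-1/2})$. Therefore
$$e^*(\mathcal C)=\frac{|\mathcal C|}{1-\gamma}+\frac{w(\mathcal C)-|\mathcal C|}\gamma+O\big(Y+\sqrt{|\mathcal C|}\big).$$
In both models $\max e^*=O(\max w)=O_{\mathbb P}(\beta n)$, and $\sqrt{\beta n}\log^2n=o(\beta^{9/8}n)$. Substituting into (25) proves the lemma. ∎

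**Proof of the theorem.** In cases (A) and (B), the error in Lemma 5 is $O_{\mathbb P}(n^{7/16})$, while the normalising size is $n^{1/2-o(1)}$. In case (C), the error is $o_{\mathbb P}(ne^{-T/2})$. The bound $|\mathcal C|\le w(\mathcal C)$ controls the $\ell^3$ tails. So (16), (24) and (11) give (A), (B) and (C), respectively. The statements about $\zeta$ and about a fixed vertex follow from Steps 4 and 5 of Section 6. ∎
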